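\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}

\title[Equidistribution of finite sets and illumination]{Equidistribution of finite sets and illumination\\ on translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
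We show that, on average over a Teichm\"uller disc, every finite subset of a translation surface is locally as evenly spread as a random one, up to an absolute constant. The subset is also globally equidistributed once its size exceeds a polynomial in the genus. We deduce a polynomial form of the illumination theorem: apart from polynomially many exceptional sources, every source reaches all but polynomially many points, and for arbitrarily large $L$ it reaches each of them by at least $(1-\eps)\pi L^2$ segments of length at most $L$. Examples show that polynomial growth is necessary. The proofs use the second variation of a Green energy and do not rely on the classification of orbit closures.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
Let $X$ be a compact connected Riemann surface of genus $g$ with a non-zero holomorphic differential $\omega$, and let $\Sigma\subset X$ be a non-empty finite set containing the zeros of $\omega$. Such triples form the strata of differentials, where marked regular points count as zeros of order zero. The differential makes $X$ a \emph{translation surface}, which we normalize to have area $1$. Its cone angles at $\Sigma$ add up to $2\pi n$, where
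\[
n=2g-2+|\Sigma|.
\]

Additional marked points on these surfaces are studied from two sides. In algebraic geometry, relations between them define double ramification loci. Chen, Grushevsky, Holmes, M\"oller and Schmitt \cite{CGHMS} placed these loci and the compactified strata in a common logarithmic framework. In flat geometry, such relations can hide points from each other. Two points of $X\setminus\Sigma$ \emph{see each other} if they are equal or are joined by a straight segment disjoint from $\Sigma$. Otherwise each is \emph{dark} from the other.

Leli\`evre, Monteil and Weiss \cite{LMW} proved that every point has only finitely many dark points. Their proof rests on the orbit closure theorems of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, and it gives no estimate for the number of dark points. The aim of this paper is to obtain estimates that are polynomial in $n$. For distinct $x,y\in X\setminus\Sigma$, let $S_{x,y}(L)$ be the number of straight segments from $x$ to $y$ that avoid $\Sigma$ and have length at most $L$. Throughout, $C$ and $c$ denote positive, effectively computable absolute constants, which may change from line to line.

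\begin{theorem}\label{thm:light}
For $0<\eps<1$ there is an integer $N_0\le C\eps^{-15}n^5\log(2n)$ with the following properties.
\begin{enumerate}
\item If $A,B\subset X\setminus\Sigma$ each have at least $N_0$ points, then some point of $A$ sees some point of $B$.
\item There is a set $Z\subset X\setminus\Sigma$ with $|Z|<N_0$ such that, for every $x\notin Z\cup\Sigma$, all but fewer than $N_0$ points $y\notin\Sigma\cup\{x\}$ satisfy
\begin{equation}\label{eq:count}
\limsup_{L\to\infty}\frac{S_{x,y}(L)}{\pi L^2}\ \ge\ 1-\eps .
\end{equation}
\end{enumerate}
In particular, all but $Cn^5\log(2n)$ sources have at most $Cn^5\log(2n)$ dark points.
\end{theorem}

The quantity $\pi L^2$ is the natural one to compare with, since it is the integral of $S_{x,y}(L)$ over $y$. There are surfaces on which almost every source has at least $cn^{3/2}$ dark points; see Section~\ref{sec:examples}.

Theorem~\ref{thm:light} is a consequence of an equidistribution statement. Let $a_t=\operatorname{diag}(e^t,e^{-t})$, let $k_\theta$ be the rotation by $\theta$, and set $X_{t,\theta}=a_tk_\theta X$. We regard all these surfaces as flat metrics on the same space, with the same area measure and the same straight segments. For a function $F(t,\theta)$ we write
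\[
\Av_T F=\frac1{2\pi(T-1)}\int_1^T\!\!\int_0^{2\pi}F(t,\theta)\,d\theta\,dt ,
\]
and proportions of parameters $(t,\theta)$ refer to this average.

For a point $p$ of a translation surface, let $\rho(p)$ be the radius of the largest embedded open Euclidean disc centered at $p$ and disjoint from $\Sigma$. Fix a smooth function $\beta\colon[0,\infty)\to[0,\infty)$ that is constant near $0$, is supported in $[0,1)$, and satisfies $\int_{\RR^2}\beta(|w|)\,dw=1$. When $\rho(p)\ge r$, the function
\[
\beta_{p,r}=r^{-2}\beta\bigl(\dist(p,\cdot)/r\bigr)
\]
is a smooth probability density. We say that a finite set $Y$ is \emph{$(\eps,r)$-uniform} if
\[
\Bigl|\frac1{|Y|}\sum_{y\in Y}\beta_{p,r}(y)-1\Bigr|\le\eps
\qquad\text{for every $p$ with }\rho(p)\ge r .
\]

\begin{theorem}\label{thm:equi}
Let $0<\eps,r<1$, and let $Y\subset X\setminus\Sigma$ be any finite set with
\[
|Y|\ \ge\ C\eps^{-4}r^{-6}\bigl(\eps^{-2}n^2\log(2n)+\log(1/r)\bigr).
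\]
Then for all sufficiently large $T$, the set $Y$ is $(\eps,r)$-uniform in $X_{t,\theta}$ for a proportion at least $1-\eps$ of the parameters $(t,\theta)$.
\end{theorem}

No Diophantine condition is imposed on $X$ or $Y$. They affect only how large $T$ must be. For test functions that are divergences, we obtain square-root cancellation with a constant that does not even depend on the genus.

\begin{theorem}\label{thm:var}
Let $y_1,\dots,y_N\in X\setminus\Sigma$ be distinct, let $w_1,\dots,w_N\in\RR$, and let $r>0$. Define
\[
V(t,\theta)=\sup_\psi\Bigl|\sum_{i=1}^N w_i\,(\dv\psi)(y_i)\Bigr|,
\]
where $\psi$ runs over the smooth, compactly supported vector fields on $X_{t,\theta}\setminus\Sigma$ with $\s\sum_{j=0}^3r^{2j-4}\|\nabla^j\psi\|_{L^2}^2\le1$. Then
\[
\limsup_{T\to\infty}\Av_T V^2\ \le\ C\sum_{i=1}^N w_i^2 .
\]
\end{theorem}

The right-hand side has the correct order. If the $w_i$ are given independent random signs, then the expectation of $V^2$ is at least $c\sum w_i^2$, the sum being over the points with $\rho(y_i)\ge r$.

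\subsection{Related topics}

\subsubsection{Illumination and blocking}
Tokarsky \cite{Tok} found the first polygonal rooms with a dark pair of points, and Hubert, Schmoll and Troubetzkoy \cite{HST} studied illumination on lattice surfaces. Following \cite{LMW}, Apisa and Wright \cite{AW} described the finitely blocked pairs on surfaces that are not torus covers, and Wolecki \cite{Wol} showed that a rational polygon has only finitely many dark pairs. These later results also depend on \cite{EM,EMM}. By unfolding, Theorem~\ref{thm:light} applies to rational polygons, with bounds that are polynomial in the number of sides and the common denominator of the angles.

We fall short of a polynomial bound for \emph{every} source. For $x\in Z$ our method still shows that the set of exceptional $y$ is finite, but the bound is not polynomial; see Remark~\ref{rem:all}. We do not know whether $Z$ can be taken to be empty. Polygons with irrational angles are not treated here.

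\subsubsection{Dilations of finite sets}
Glasner \cite{Gla} proved that every infinite subset of the circle has integer dilates that are arbitrarily dense, and Alon and Peres \cite{AP} gave polynomial bounds for finite subsets. Theorem~\ref{thm:equi} is an analogue for translation surfaces, where Fourier series are not available.

\subsubsection{The theta class}
Our argument was suggested by the geometry of double ramification loci, although it uses none of their theory. The class of the theta divisor, pulled back along a weighted sum $\sum w_iy_i$ of marked points with $\sum w_i=0$, is semi-positive. By Hain's formula \cite{Hain}, it equals $\frac12\sum w_i^2\psi_i$ up to boundary terms. Over a Teichm\"uller curve, all marked regular points have the same $\psi$-class. One therefore expects a non-negative quantity attached to the divisor whose average is bounded in terms of $\sum w_i^2$ alone. We construct such a quantity directly, on every Teichm\"uller disc.

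\subsection{Sketch of the proof}
Fix a density $f$ on $X$ and a number $m>0$. The energy $\langle(m^2-\Delta)^{-1}f,f\rangle$ is a non-negative function on the Teichm\"uller disc. We show that it is superharmonic and write its Laplacian as minus a sum of squares. Consequently, the integral of these squares over all times $t\ge1$ is bounded by the initial energy. This computation is close in spirit to Forni's use of Cauchy--Riemann operators and to his variational formulas for the Hodge norm \cite{For97,For02}.

To follow a finite set up to time $T$, we replace its points by discs whose radius is exponentially small in $T$. The initial energy is then of order $T\sum w_i^2$, so the squares have average size $\sum w_i^2$. This gives Theorem~\ref{thm:var}.

Local evenness does not yet exclude that the set has different densities on the two sides of a narrow neck. To exclude this, we take $m^{-2}$ larger than the oscillation of a Green potential. Quantitative non-divergence bounds the systole from below only by an exponentially small number. However, the potential depends on the \emph{logarithm} of the systole, which is why the final bounds are polynomial.

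\subsection*{Outline of the paper}
In Section~\ref{sec:energy} we study the energy and prove Theorem~\ref{thm:var}. Section~\ref{sec:typical} describes the geometry of $X_{t,\theta}$ for most $\theta$, and Section~\ref{sec:potential} bounds Green potentials in terms of this geometry. Theorems~\ref{thm:equi} and~\ref{thm:light} are proved in Section~\ref{sec:proofs}. Section~\ref{sec:examples} gives lower bounds.

\section{The energy along a Teichm\"uller disc}\label{sec:energy}

\subsection{The second variation}
The brackets $\langle\cdot,\cdot\rangle$ and norms $\|\cdot\|$ refer to real $L^2$ spaces for the area measure. The Sobolev space $H^1(X)$ is the same for all surfaces in the $\mathrm{SL}_2(\RR)$-orbit of $X$. The Dirichlet form $Q(u,v)=\langle\nabla u,\nabla v\rangle$ depends on a point of the hyperbolic plane $\mathbb H=\mathrm{SO}(2)\backslash\mathrm{SL}_2(\RR)$.

Fix $m>0$ and a bounded function $f$ on $X$, and set $Q_m=Q+m^2\langle\cdot,\cdot\rangle$. At each point of $\mathbb H$, let $u\in H^1(X)$ be the solution of
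\begin{equation}\label{eq:u}
Q_m(u,v)=\langle f,v\rangle\qquad\text{for all }v\in H^1(X).
\end{equation}
The \emph{energy} $E=\langle f,u\rangle=Q_m(u,u)$ is a smooth non-negative function on $\mathbb H$. We define
\[
\cD=-\tfrac12\Delta_{\mathbb H}E,
\]
where $\Delta_{\mathbb H}$ is the Laplacian of the metric of curvature $-1$.

\begin{proposition}\label{prop:squares}
We have $\cD\ge0$. Moreover, at each point of $\mathbb H$ and for every smooth vector field $\chi$ with compact support in $X\setminus\Sigma$,
\begin{equation}\label{eq:test}
\langle\nabla u,\chi\rangle^2\ \le\ \cD\cdot\bigl(\|\chi\|^2+2m^{-2}\|\nabla\chi\|^2\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $(\xi_1,\xi_2)$ be flat coordinates on $X$. In upper half-plane coordinates $s+i\sigma$ on $\mathbb H$, an orthonormal frame for the corresponding flat metric is
\[
A=\sigma^{1/2}\partial_{\xi_1},\qquad B=\sigma^{-1/2}(\partial_{\xi_2}-s\,\partial_{\xi_1}),
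\]
and $\Delta_{\mathbb H}=\sigma^2(\partial_s^2+\partial_\sigma^2)$. Introduce the symmetric forms
\[
P_1(v,v')=\langle Av,Av'\rangle-\langle Bv,Bv'\rangle,\qquad
P_2(v,v')=\langle Av,Bv'\rangle+\langle Bv,Av'\rangle .
\]
Direct differentiation gives $\sigma\partial_\sigma Q=P_1$, $\sigma\partial_sQ=-P_2$ and $\Delta_{\mathbb H}Q=2Q$.

Set $v_1=-\sigma\partial_\sigma u$ and $v_2=\sigma\partial_su$. Differentiating \eqref{eq:u}, we find that $Q_m(v_i,\cdot)=P_i(u,\cdot)$. If a prime denotes either partial derivative, then $E'=-Q'(u,u)$ and $E''=-Q''(u,u)+2Q_m(u',u')$. Hence
\begin{align*}
\cD&=Q(u,u)-Q_m(v_1,v_1)-Q_m(v_2,v_2)\\
&=Q(u,u)+Q_m(v_1,v_1)+Q_m(v_2,v_2)-2P_1(u,v_1)-2P_2(u,v_2).
\end{align*}
Now put
\[
e_1=Au-Av_1-Bv_2,\qquad e_2=Bu+Bv_1-Av_2 .
\]
Since $X$ is closed, $\langle Av_1,Bv_2\rangle-\langle Bv_1,Av_2\rangle=\int_Xdv_1\wedge dv_2=0$. Expanding the squares therefore yields
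\begin{equation}\label{eq:squares}
\cD=\|e_1\|^2+\|e_2\|^2+m^2\|v_1\|^2+m^2\|v_2\|^2 .
\end{equation}
For $\chi=\chi_1A+\chi_2B$, integration by parts gives
\[
\langle\nabla u,\chi\rangle=\langle e_1,\chi_1\rangle+\langle e_2,\chi_2\rangle-\langle v_1,A\chi_1-B\chi_2\rangle-\langle v_2,B\chi_1+A\chi_2\rangle .
\]
Inequality \eqref{eq:test} follows from \eqref{eq:squares} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:budget}
Let $E_0$ be the energy on $X$ itself, and let $\overline\cD(t)$ be the mean over $\theta$ of the value of $\cD$ at $X_{t,\theta}$. Then
\[
\int_1^\infty\overline\cD(t)\,dt\le \tfrac12E_0 .
\]
\end{lemma}

\begin{proof}
As $\theta$ varies, $X_{t,\theta}$ runs uniformly over the hyperbolic circle of radius $2t$ around $X$. Let $\overline E(t)$ be the mean of $E$ over this circle. Then
\[
\bigl(\sinh(2t)\,\overline E{}'(t)\bigr)'=-8\sinh(2t)\,\overline\cD(t).
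\]
Integrating twice and using $\overline E\ge0$, we obtain
\[
E_0\ \ge\ 4\int_0^\infty\sinh(2t)\log(\coth t)\,\overline\cD(t)\,dt .
\]
Since $\log\coth t\ge2e^{-2t}$, we have $\sinh(2t)\log\coth t\ge1-e^{-4t}\ge\frac12$ for $t\ge1$.
\end{proof}

\subsection{Point masses}
Let $y_i$ and $w_i$ be as in Theorem~\ref{thm:var}. For large $T$, set $\eta=e^{-6T}$ and
\begin{equation}\label{eq:fT}
f_T=\sum_i\frac{w_i}{\pi\eta^2}\,\mathbf 1_{B(y_i,\eta)},
\end{equation}
where the discs are taken in the metric of $X$. Denote by $\cD_T$ the function $\cD$ associated with $f_T$.

Fix $m$. The kernel of $(m^2-\Delta)^{-1}$ on $X$ equals $\frac1{2\pi}\log(1/\dist)+O(1)$ near $(y_i,y_i)$, and it is bounded near $(y_i,y_j)$ for $i\ne j$. Thus $E_0=\frac{3T}{\pi}\sum w_i^2+O(1)$ as $T\to\infty$. Lemma~\ref{lem:budget} gives
\begin{equation}\label{eq:avD}
\Av_T\cD_T\le\sum_iw_i^2\qquad\text{for all sufficiently large }T .
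\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Take $m=1/r$ and $f=f_T$. For an admissible field $\psi$ on $X_{t,\theta}$, equation \eqref{eq:u} and integration by parts give
\[
\langle f_T,\dv\psi\rangle=-\langle\nabla u,(m^2-\Delta)\psi\rangle .
\]
By \eqref{eq:test} and the normalization of $\psi$, the square of this number is at most $C\cD_T$.

For $t\le T$, the $H^2$-norm of $\dv\psi$ in the metric of $X$ is $O(e^{2T})$. Apply the embedding $H^2\subset C^{0,1/2}$ on fixed small discs around the $y_i$. It shows that
\[
\Bigl|\langle f_T,\dv\psi\rangle-\sum_iw_i(\dv\psi)(y_i)\Bigr|=O(e^{2T}\eta^{1/2})=O(e^{-T}),
\]
uniformly in $\psi$, $\theta$ and $t\le T$. Hence $V^2\le C\cD_T+o(1)$, and \eqref{eq:avD} completes the proof.
\end{proof}

\section{The geometry of a typical surface}\label{sec:typical}

A \emph{saddle connection} is a straight segment that has its endpoints in $\Sigma$ and meets $\Sigma$ nowhere else. We write $\sys$ for the length of the shortest one. Cylinders are maximal open cylinders in $X\setminus\Sigma$, and the modulus of a cylinder is its height divided by its circumference. A cylinder is \emph{long} if its modulus exceeds $1$. Let $\mathfrak m$ be the sum of the moduli of the long cylinders.

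\begin{proposition}\label{prop:typical}
Let $0<\eps<1$, and suppose that $e^t\sys(X)\ge2$ and $t\ge1$.
\begin{enumerate}
\item For a proportion at least $1-\eps$ of the angles $\theta$, the surface $X_{t,\theta}$ satisfies
\[
\log(1/\sys)\le Cn\log(2n/\eps)\qquad\text{and}\qquad\mathfrak m\le Cn^2/\eps^2 .
\]
\item If $r^2\le c\,\eps^3/n$, then the mean over $\theta$ of the area of $\{\rho<2r\}\subset X_{t,\theta}$ is at most $\eps$.
\end{enumerate}
\end{proposition}

The bound on the systole comes from the non-divergence argument of Kerckhoff, Masur and Smillie \cite{KMS}, in the form given by Minsky and Weiss \cite{MW}. We include the argument because we need to know how it depends on $n$.

\subsection{Two geometric lemmas}
Two distinct saddle connections \emph{cross} if their interiors meet. A pairwise non-crossing family has at most $3n$ members, since it extends to a triangulation. Let $e(L)$ be the largest size of such a family whose members all have length at most $L$.

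\begin{lemma}\label{lem:isolated}
Suppose that $L\le L'/3$, that $3nL^2<1$, and that $e(L)=e(L')\ge1$. Then there is a saddle connection $\delta$ of length at most $L$ such that every saddle connection crossing $\delta$ is longer than $L'/3$.
\end{lemma}

\begin{proof}
Choose a family $\cE$ realizing $e(L)$. Any saddle connection of length at most $L'$ that crosses no member of $\cE$ must belong to $\cE$. Cutting along $\cE$ gives at most $6n$ pieces.

Suppose that a piece has a corner of angle less than $\pi$ at a vertex $v$. Develop the triangle spanned by the two sides of this corner. Sweep it, starting from $v$, by segments parallel to its third side, until a point of $\Sigma$ is met. No member of $\cE$ enters the open swept triangle, since it can neither cross the two sides nor end at $v$ between them.

If the interior of the last segment contained a point of $\Sigma$, then joining this point to $v$ would enlarge $\cE$. Therefore the entire triangle is swept, and its third side is a saddle connection of length at most $2L$. This side belongs to $\cE$, so the piece is the triangle, which has area at most $L^2/2$. As $3nL^2<1$, some piece $\Omega$ has all its corner angles at least $\pi$.

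Let $\delta\in\cE$ be a side of $\Omega$, and suppose that a saddle connection of length at most $L'/3$ crosses it. Follow this saddle connection from $\delta$ into $\Omega$ until it first meets $\cE$ or $\Sigma$, and call the resulting segment $\gamma$. Extend $\gamma$ along the sides of $\Omega$ to a path with endpoints in $\Sigma$, of length at most $L'/3+2L\le L'$. The shortest path in $\Omega$ homotopic to this one consists of saddle connections of length at most $L'$, so it lies in $\partial\Omega$.

It follows that $\gamma$ is homotopic, relative to its endpoints, to a path in $\partial\Omega$ without backtracking. That path is a local geodesic of $\Omega$, because all corner angles are at least $\pi$. Since $\Omega$ has non-positive curvature, homotopic local geodesics coincide. This is a contradiction, as $\gamma$ passes through the interior of $\Omega$.
\end{proof}

Let $d(p)=\dist(p,\Sigma)$. The functions $\rho\le d$ are both $1$-Lipschitz, and
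\begin{equation}\label{eq:cones}
\area\{d\le\lambda\}\le\pi n\lambda^2 .
\end{equation}

\begin{lemma}\label{lem:cyl}
The long cylinders are pairwise disjoint, and there are at most $n$ of them. If $\rho(p)<d(p)$, then $\rho(p)\ge\sys/2$. If $0<\rho(p)\le d(p)/4$, then $p$ lies in a long cylinder of circumference $2\rho(p)$.
\end{lemma}

\begin{proof}
If two distinct cylinders meet, then a closed geodesic of each passes all the way across the other. The circumference of each is then at least the height of the other, so they cannot both be long. Each end of a cylinder occupies an angle of at least $\pi$ at $\Sigma$, which gives the bound $n$.

The exponential map at $p$ is an isometric immersion on the disc of radius $d(p)$. If $\rho(p)<d(p)$, it identifies two points of the closed disc of radius $\rho(p)$. Their difference $w$ is the holonomy of a closed geodesic, so $\sys\le|w|\le2\rho(p)$. Moreover, the exponential map is invariant under translation by $w$ wherever both values are defined.

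If $\rho(p)\le d(p)/4$, this invariance forces $|w|=2\rho(p)$. The disc of radius $d(p)$ then contains a rectangle centered at $p$ with base $w$ and height $3|w|$. Its image lies in a cylinder of modulus at least $3$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:typical}}
We regard $\theta$ as an element of $\RR/\pi\ZZ$, equipped with its invariant probability measure $|\cdot|$. Let $\delta$ be a saddle connection or a closed geodesic. For $L\le1$, let $J_\delta(L)$ be the set of $\theta$ for which $\delta$ has length at most $L$ in $X_{t,\theta}$.

The squared length has the form $a^2+b^2\sin^2(\theta-\theta_0)$, and its maximum exceeds $1$. Hence $J_\delta(L)$ is empty or is a proper arc, of half-length $\arcsin(\sqrt{L^2-a^2}/b)$. The convexity of $\arcsin$ gives
\begin{equation}\label{eq:good}
|J_\delta(L)|\le\frac L{L'}\,|J_\delta(L')|\qquad\text{for }L\le L'\le1 .
\end{equation}

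\emph{The systole.} Let $K\ge3$, and put $L_j=K^{j-3n}/(2\sqrt n)$ for $0\le j\le3n$. Suppose that $\sys(X_{t,\theta})\le L_0$. Then $1\le e(L_0)\le\dots\le e(L_{3n})\le3n$, so $e(L_j)=e(L_{j+1})$ for some $j<3n$. By Lemma~\ref{lem:isolated}, some $\delta$ is \emph{$j$-isolated at $\theta$}. By this we mean that it has length at most $L_j$ and is crossed by no saddle connection of length at most $L_{j+1}/3$.

Let $\cF_j$ be the set of saddle connections that are $j$-isolated at some angle, and choose such an angle $\theta_\delta$ for each $\delta\in\cF_j$. We claim that every $\theta$ lies in at most $6n$ of the arcs $J_\delta(L_{j+1}/3)$ with $\delta\in\cF_j$.

To see this, lift the arcs containing $\theta$ to intervals of $\RR$ containing a fixed lift of $\theta$. If $\theta_\delta\le\theta_{\delta'}\le\theta$, then $\delta$ has length at most $L_{j+1}/3$ at the angle $\theta_{\delta'}$, so it does not cross $\delta'$. Thus at most $3n$ of the arcs have $\theta_\delta\le\theta$. The same holds on the other side of $\theta$, which proves the claim.

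By \eqref{eq:good}, the set of angles with $\sys\le L_0$ has measure at most
\[
\sum_{j<3n}\ \sum_{\delta\in\cF_j}|J_\delta(L_j)|\ \le\ 3n\cdot\frac3K\cdot6n .
\]
For $K=108n^2/\eps$ this is $\eps/2$, and $\log(1/L_0)\le Cn\log(2n/\eps)$.

\emph{The cylinders.} A cylinder of area $a$ and circumference $\ell$ has modulus $a/\ell^2$. By \eqref{eq:good}, for each cylinder and each $M>1$,
\[
|\{\theta:\Mod\ge M\}|\le M^{-1/2}\,|\{\theta:\Mod>1\}| .
\]
We sum this inequality over all cylinders, first with weight $1$ and then with the area as weight, and use Lemma~\ref{lem:cyl}. On average over $\theta$, the cylinders of modulus at least $M$ number at most $nM^{-1/2}$ and have total area at most $M^{-1/2}$.

Let $M_1=(4n/\eps)^2$. Outside a set of angles of measure $\eps/4$, all moduli are less than $M_1$. The sum of $\min(\Mod,M_1)$ over the long cylinders has mean at most
\[
n+\int_1^{M_1}nM^{-1/2}\,dM\le8n^2/\eps .
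\]
By Markov's inequality, $\mathfrak m\le32n^2/\eps^2$ outside a set of measure $\eps/2$. This proves (1).

For (2), Lemma~\ref{lem:cyl} shows that a point with $\rho<2r$ either has $d\le8r$ or lies in a long cylinder of circumference less than $4r$. Such a cylinder has area at most $16r^2M$ if its modulus is less than $M$. Together with \eqref{eq:cones}, this bounds the mean area by
\[
64\pi nr^2+16nr^2M+M^{-1/2}.
\]
It remains to take $M=9/\eps^2$. \qed

\section{Green potentials}\label{sec:potential}

In this section we work on a single translation surface of area $1$. We set $s_0=\frac14\min(\sys,1)$.

\begin{proposition}\label{prop:osc}
Suppose that $\rho(p)\ge r$, and let $h\in H^1(X)$ solve $-\Delta h=\beta_{p,r}-1$. Then
\[
\osc h:=\max h-\min h\ \le\ C\bigl(n\log(1/s_0)+\mathfrak m+\log(1/r)\bigr).
\]
\end{proposition}

We apply Talenti's level set method \cite{Tal} in a conformal metric that enlarges the thin parts. Put $\rho_*=\max(\rho,s_0)\le1$, and let $\area_*$ and $\ell_*$ denote area and length for the metric $\rho_*^{-1}|\omega|$.

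Where $\rho>d/4$, we have $\rho_*\ge\frac14\max(d,s_0)$. Lemma~\ref{lem:cyl} describes the remaining points. Using \eqref{eq:cones}, we obtain
\begin{equation}\label{eq:Astar}
A_*:=\area_*(X)\le16\int_X\frac1{\max(d,s_0)^2}+4\mathfrak m\le Cn\log(1/s_0)+4\mathfrak m .
\end{equation}

\begin{lemma}\label{lem:iso}
Let $U\subset X$ be an open set whose boundary is smooth and disjoint from $\Sigma$. If $\area_*(U)\le A_*/2$, then
\[
\ell_*(\partial U)^2\ge\min\bigl(\area_*(U),\tfrac1{100}\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $\ell_*(\partial U)\le1/10$. Let $\gamma$ be a component of $\partial U$, and let $q\in\gamma$. Since $\rho_*$ is $1$-Lipschitz, $\log\rho_*$ varies by at most $1/10$ along $\gamma$. The flat length of $\gamma$ is therefore at most $2\ell_*(\gamma)\rho_*(q)\le\rho_*(q)/5$.

If $\rho(q)\ge s_0/2$, then $\gamma$ lies in the Euclidean disc of radius $\rho_*(q)/5<\rho(q)$ around $q$. On this disc, $\rho_*\ge\frac45\rho_*(q)$. If $\rho(q)<s_0/2$, then $d(q)=\rho(q)$ by Lemma~\ref{lem:cyl}. In this case $\gamma$ lies in the standard cone of radius $s_0$ around a point of $\Sigma$, where $\rho_*=s_0$.

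The Euclidean isoperimetric inequality holds on cones of angle at least $2\pi$. Hence, in both cases, $\gamma$ bounds a disc whose $\area_*$ is at most $\ell_*(\gamma)^2$. Since $X$ is not a sphere, the discs obtained from the various components are nested or disjoint, and the complement of their union is connected. So either $U$ or its complement is contained in this union, which gives $\area_*(U)\le\ell_*(\partial U)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:osc}]
The function $h$ is continuous on $X$ and smooth away from $\Sigma$. Let $\lambda_0$ be a median of $h$ with respect to $\area_*$, and put $a(\lambda)=\area_*\{h>\lambda\}$. Choose $K$ with $1\le K\le Cr^{-2}$ such that $|\beta_{p,r}-1|\le K$.

For almost every $\lambda\in(\lambda_0,\max h)$, the level set is smooth and disjoint from $\Sigma$. The divergence theorem and the coarea formula give
\[
\int_{h=\lambda}|\nabla h|=\int_{h>\lambda}(\beta_{p,r}-1)\le\min\bigl(1,Ka(\lambda)\bigr),
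\qquad
\int_{h=\lambda}\frac{\rho_*^{-2}}{|\nabla h|}\le-a'(\lambda).
\]
By Lemma~\ref{lem:iso} and the Cauchy--Schwarz inequality,
\[
\min\bigl(a(\lambda),\tfrac1{100}\bigr)\le\ell_*(\{h=\lambda\})^2\le-a'(\lambda)\,\min\bigl(1,Ka(\lambda)\bigr).
\]
Integrating over $\lambda$, we get
\[
\max h-\lambda_0\le\int_0^{A_*}\frac{\min(1,Ka)}{\min(a,1/100)}\,da\le1+\log K+100A_* .
\]
The same argument applies to $-h$, and \eqref{eq:Astar} finishes the proof.
\end{proof}

\section{From equidistribution to illumination}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:equi}}
Apply Proposition~\ref{prop:typical}(1) with $\eps/3$, and then Proposition~\ref{prop:osc}. We obtain a number $R$ with
\[
1\le R\le C\bigl(\eps^{-2}n^2\log(2n)+\log(1/r)\bigr)
\]
and the following property. For large $T$, outside a proportion $\eps/2$ of the parameters, the potential $h$ of every $\beta_{p,r}$ on $X_{t,\theta}$ satisfies $\osc h\le R$. Consider such a parameter, and write $b=\beta_{p,r}$.

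Set $m^2=\eps/(3R)$. Let $f_T$ be given by \eqref{eq:fT} for the points of $Y$, with all weights equal to $1/|Y|$, and let $u$ be the solution of \eqref{eq:u}. The maximum principle gives $u\ge0$, and taking $v=1$ in \eqref{eq:u} gives $\int m^2u=1$. Thus $f_T$ and $m^2u$ are both probability densities. Moreover,
\[
\langle f_T,b\rangle-1=Q(u,b)+m^2\langle u,b-1\rangle .
\]
The second term equals $m^2Q(u,h)=m^2\langle f_T-m^2u,h\rangle$, so its absolute value is at most $m^2R=\eps/3$. For the first term, we apply \eqref{eq:test} with $\chi=\nabla b$. Since $m,r\le1$, this gives
\[
Q(u,b)^2\le Cm^{-2}r^{-6}\,\cD_T .
\]
Finally, for $t\le T$ the function $b$ is $O(e^T)$-Lipschitz in the metric of $X$. Hence $\langle f_T,b\rangle$ differs from the mean of $b$ over $Y$ by $O(e^{-5T})$.

All these estimates are uniform in $p$. For large $T$, the set $Y$ is therefore $(\eps,r)$-uniform as soon as $\cD_T\le c\,\eps^3r^6/R$. By \eqref{eq:avD} we have $\Av_T\cD_T\le1/|Y|$. By Markov's inequality, the last condition fails for a proportion at most $CR/(\eps^3r^6|Y|)$ of the parameters. Under the hypothesis on $|Y|$, this is at most $\eps/2$. \qed

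\subsection{Proof of Theorem~\ref{thm:light}}
We may assume that $\eps\le1/10$, and it suffices to prove \eqref{eq:count} with $1-8\eps$ in place of $1-\eps$. Take $r^2=c\,\eps^3/n$ as in Proposition~\ref{prop:typical}(2). Theorem~\ref{thm:equi} then applies to all sets of a certain size
\[
N_0\le C\eps^{-15}n^5\log(2n).
\]

\emph{Two large sets.} Let $A$ and $B$ each have $N_0$ points. For large $T$, there is a parameter at which both sets are $(\eps,r)$-uniform and some point $p$ has $\rho(p)\ge r$. Both sets then meet the Euclidean disc of radius $r$ around $p$. Any two points of this disc see each other, which proves (1).

\emph{The exceptional sources.} Let $q_T(x)$ be the proportion of parameters for which $\rho(x)\ge r$ in $X_{t,\theta}$, and define
\[
Z=\Bigl\{x\in X\setminus\Sigma:\ \limsup_{T\to\infty}q_T(x)<1-4\eps\Bigr\}.
\]
Suppose that $Z$ contains a set $Y$ of $N_0$ points. Since $\rho$ is $1$-Lipschitz,
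\[
\int_{\{p:\,\rho(p)\ge2r\}}\beta_{p,r}(y)\,dp\ \le\ \mathbf 1_{\{\rho\ge r\}}(y).
\]
Whenever $Y$ is $(\eps,r)$-uniform, the fraction of its points with $\rho\ge r$ is thus at least $(1-\eps)\area\{\rho\ge2r\}$. Averaging over the parameters and using Proposition~\ref{prop:typical}(2), we find
\[
\frac1{N_0}\sum_{y\in Y}q_T(y)\ge1-3\eps-o(1).
\]
This contradicts the definition of $Z$. Hence $|Z|<N_0$.

\emph{Counting segments.} Let $x\notin Z\cup\Sigma$. Suppose that there is a set $Y$ of $N_0$ points and a number $\kappa<1-8\eps$ such that $S_{x,y}(L)\le\kappa\pi L^2$ for all $y\in Y$ and all large $L$. Define
\[
F_y(t,\theta)=\sum_\gamma r^{-2}\beta\bigl(|a_tk_\theta v_\gamma|/r\bigr),
\]
where $\gamma$ runs over the segments from $x$ to $y$ that avoid $\Sigma$, and $v_\gamma\in\RR^2$ is the holonomy of $\gamma$ in $X$.

If $\rho(x)\ge r$ in $X_{t,\theta}$, then $F_y(t,\theta)\ge\beta_{x,r}(y)$. There are arbitrarily large $T$ with $q_T(x)\ge1-5\eps$. For these $T$, Theorem~\ref{thm:equi} gives
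\begin{equation}\label{eq:lower}
\frac1{N_0}\sum_{y\in Y}\Av_TF_y\ \ge\ (1-6\eps)(1-\eps)\ \ge\ 1-7\eps .
\end{equation}

We now bound the same average from above. A segment of length $\ell$ contributes at times $t\le T$ only if $\ell\le e^T$. After a shift of the angle, we can write $a_tk_\theta v_\gamma=\ell\,(e^t\sin\varphi,e^{-t}\cos\varphi)$. The summand vanishes unless $|\sin\varphi|\le r/\ell$. For $\ell\ge2$, the map from $(t,\varphi)$ to this vector is injective on that region, and its Jacobian has absolute value $\ell^2\cos2\varphi\ge\ell^2-2$. It follows that
\[
\frac1{2\pi}\int_1^\infty\!\!\int_0^{2\pi}r^{-2}\beta\bigl(|a_tk_\theta v_\gamma|/r\bigr)\,d\theta\,dt\ \le\ \frac1{2\pi(\ell^2-2)} .
\]
For each of the finitely many segments with $\ell<2$ the integral is finite, because the set of contributing angles has measure $O(e^{-t})$. Summation by parts now gives
\[
(T-1)\Av_TF_y\le\kappa T+O(1).
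\]
This contradicts \eqref{eq:lower} and proves (2). \qed

\begin{remark}\label{rem:all}
The last step uses only that $\rho(x)\ge r$ for most parameters. For an arbitrary $x\in X\setminus\Sigma$, Proposition~\ref{prop:typical}(1) applied to $\Sigma\cup\{x\}$ provides this with $r=\exp(-Cn\log(2n/\eps))$. Hence \eqref{eq:count} holds for every source $x$ and all but finitely many $y$. This recovers the finiteness theorem of \cite{LMW}, but the bound obtained in this way is not polynomial in $n$.
\end{remark}

\section{Lower bounds}\label{sec:examples}

The following examples use the familiar blocking of segments on a torus by their division points; compare \cite{HST,LMW}.

\begin{proposition}
Let $M\ge2$ be even, let $X=\RR^2/\ZZ^2$, and let $\Sigma$ be the group of $M$-torsion points, so that $n=M^2$.
\begin{enumerate}
\item Every non-torsion point has at least $n^{3/2}/8$ dark points.
\item There are two sets of $n/4$ points such that no point of one sees a point of the other.
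\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $jx+(M-j)y=0$ in $X$, where $0<j<M$. Lift any segment from $x$ to $y$ to a segment $[\tilde x,\tilde y]$ in the plane. Its interior contains the point $(j\tilde x+(M-j)\tilde y)/M$, which lies in $M^{-1}\ZZ^2$. Hence $y$ is dark from $x$.

For a given non-torsion point $x$, this equation has $(M-j)^2$ solutions $y$. None of them is a torsion point or equals $x$. A common solution for two values of $j$ would make $x-y$ torsion, and then $x$ would be torsion as well. So $x$ has at least $\sum_{j=1}^{M-1}j^2\ge M^3/8$ dark points, which proves (1).

For (2), fix a non-torsion point $z$, and take the solution sets of $(M/2)x=z$ and $(M/2)y=-z$.
\end{proof}

A double cover of this torus branched over $\Sigma$ has genus $g=1+M^2/2$, and all its marked points are zeros of the differential. Dark pairs lift to dark pairs. Therefore lower bounds of order $g^{3/2}$ and $g$ also hold on surfaces without marked regular points. The optimal exponent for the number of dark points of a typical source lies between $3/2$ and $5$.

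\end{document}
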